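\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cx}{\mathcal{X}}
\newcommand{\cs}{\mathcal{S}}
\newcommand{\ch}{\mathcal{H}}
\newcommand{\cf}{\mathcal{F}}
\newcommand{\cj}{\mathcal{J}}
\newcommand{\cv}{\mathcal{V}}
\newcommand{\ca}{\mathcal{A}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\bk}[2]{\langle #1|#2\rangle}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\slim}{s-lim}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
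\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Asymptotic completeness of many-body systems]{On the asymptotic completeness of many-body systems and the optimal decay of the interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove asymptotic completeness for the nonrelativistic many-body Hamiltonians of Damak and Georgescu, which include creation-annihilation processes. The interactions may be nonlocal and need only satisfy the Enss condition, which settles their conjecture. We also treat long range forces of order $|x|^{-\mu}$, $\mu>\sqrt3-1$, which are additive when particles merge. Both restrictions on the long range forces are sharp. For every $\mu<\sqrt3-1$ completeness fails already for three particles in $\R^3$ with smooth radial pair potentials, so the exponent of Enss and Derezi\'nski cannot be lowered. Without additivity it fails for every $\mu<1$.
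\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
The systems considered here consist of finitely many $N$-body systems, with various $N$, between which transitions may occur. Damak and Georgescu \cite{DaG} proved the Mourre estimate and the limiting absorption principle for their nonrelativistic Hamiltonians, allowing both short and long range interactions. In \cite[\S2.12]{DaG} they conjectured asymptotic completeness in the short range case. Our purpose is to prove this conjecture and to find out how far it extends to long range interactions.

For a fixed number of particles, short range completeness is due to Sigal and Soffer \cite{SS}, and other proofs were given by Graf \cite{Gr} and Yafaev \cite{Ya1}. For a variable number of particles the closest result is that of Derezi\'nski \cite{De2}, who proved completeness for a class of Galilei covariant field models; see also \cite{SSZ} for spectral theory. For pair potentials of order $|x|^{-\mu}$, completeness was proved for $\mu>\sqrt3-1$ by Enss \cite{En} (three particles) and by Derezi\'nski \cite{De1} (any number). Yafaev \cite{Ya2} gave counterexamples for $\mu<1/2$. For three particles one can reach $\mu>1/2$ under additional assumptions on the potentials \cite{Wa,Ge,Sk}. To our knowledge the range $1/2\le\mu\le\sqrt3-1$ has otherwise remained open, cf.\ the survey \cite{So}.

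We show that $\sqrt3-1$ is the true threshold. The mechanism is the following. A pair of particles in a bound state of energy zero is moved, by the field of a receding third particle, into another state of energy zero and of much larger size $R$. This is repeated infinitely often. If the pair potential is of order $r^{-\mu}$, the levels in a well of size $R$ are at distance $R^{-1-\mu/2}$ from each other, so an adiabatic transfer takes a time $\tau\gg R^{1+\mu/2}$. During this time the field, of strength $\tau^{-1-\mu}$, has a noticeable effect only if $R\tau^{-\mu}\gg1$. The two conditions are compatible exactly when $\mu(1+\mu/2)<1$, that is, when $\mu<\sqrt3-1$.

\subsection{}
Section \ref{s:main} describes the framework and states the results. In Section \ref{s:prop} we construct the asymptotic velocity and in Section \ref{s:ac} we prove completeness. These two sections follow the strategy of \cite{Gr,De1,DeG} and use a variant of Yafaev's convex functions \cite{Ya1}. The additional work concerns the nonlocal interactions and the coupling of different configuration spaces. The counterexamples are in Section \ref{s:ce}, which can be read independently. They combine a Landau--Zener transition with an induction over rapidly growing scales, a device familiar from Pearson's sparse potentials \cite{Pe}. An Appendix compares our short range condition with that of \cite{DaG}.

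\subsection{Notations}
$\Delta$ is the \emph{positive} Laplacian, $P=-i\nabla$, and $Q$ is the position observable. If $Z$ is a subspace of a Euclidean space then $x_Z$ is the orthogonal projection of $x$ on $Z$ and $x^Z=x-x_Z$. We set $O=\{0\}$, $L^2(O)=\C$ and $\jap x=(1+|x|^2)^{1/2}$. The letters $C,c$ denote positive constants and $a\asymp b$ means $ca\le b\le Ca$. The closed linear span of the eigenvectors of $H$ is $\ch_{\rm pp}(H)$.

\section{Euclidean framework: main results}\label{s:main}

\subsection{Many-body Hamiltonians}
Let $\cx$ be a finite dimensional Euclidean space and $\cs$ a finite set of subspaces, stable under intersection. The state space is $\ch=\ch_\cs=\oplus_{X\in\cs}L^2(X)$. We denote by $\ch^k$ the direct sum of the Sobolev spaces of order $k$ and by $\|\cdot\|_k$ its norm. The operators $\Delta$ and $D=(P\cdot Q+Q\cdot P)/4$ act separately in each sector $L^2(X)$. A function $g$ on $\cx$ acts in $L^2(X)$ as multiplication by $g|_X$.

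For $Z\in\cs$ let $\cs_{\ge Z}=\{X\in\cs\mid X\supset Z\}$ and $\cs/Z=\{X\ominus Z\mid X\in\cs_{\ge Z}\}$. Then
\[
\ch_{\ge Z}:=\oplus_{X\supset Z}L^2(X)=L^2(Z)\otimes\ch_{\cs/Z}.
\]
Let $I^Z:\ch^2_{\cs/Z}\to\ch_{\cs/Z}$ be compact and symmetric. Let $I(Z)$ be equal to $1\otimes I^Z$ on $\ch_{\ge Z}$ and to zero on the other sectors. The off-diagonal entries of these operators create and annihilate particles. Given also real functions $v^Z$ on $Z^\perp$, we set
\begin{equation}\label{eq:H}
H=\Delta+\sum_{Z\in\cs}\big(I(Z)+v^Z(Q^Z)\big),\qquad
\eta(r)=\max_Z\|\one_{\{|x|\ge r\}}I^Z\|_{\ch^2\to\ch}.
\end{equation}
We assume one of the following conditions.
\begin{itemize}
\item[(S)] All the $v^Z$ vanish and $\int_1^\infty\eta(r)\,dr<\infty$.
\item[(L)] For some $\mu\in(\sqrt3-1,1)$ we have $\eta(r)\le Cr^{-1-\mu}$, $v^Z\in C^2$, and $|\partial^\alpha v^Z(x)|\le C\jap x^{-\mu-|\alpha|}$ for $|\alpha|\le2$.
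\end{itemize}
Condition (S) covers the short range interactions of \cite{DaG}, cf.\ the Appendix. In (L) the long range potentials of the various sectors are restrictions of a single function on $\cx$. For the particle systems of \cite[\S2.3]{DaG} this says that a composite particle feels the sum of the forces on its constituents, as is the case for Coulomb forces. We call such potentials \emph{additive}.

$H$ is self-adjoint on $\ch^2$ and bounded from below. Keeping in \eqref{eq:H} only the sectors and the terms indexed by $\cs_{\ge Z}$ we get an operator on $\ch_{\ge Z}$,
\[
H_{\ge Z}=\Delta_Z\otimes1+1\otimes H_{\cs/Z}.
\]
Both $H_{\ge Z}$ and $H_{\cs/Z}$ are again of the form \eqref{eq:H}. We need one result from \cite{DaG}, namely Theorem 2.23 combined with Proposition 2.26.

\begin{theorem}[Damak--Georgescu]\label{th:mourre}
Let $H=\Delta+\sum I(Z)$, where $I^Z:\ch^2\to\ch$ is compact and symmetric and $[D,I^Z]:\ch^2\to\ch^{-2}$ is compact. Then the thresholds and eigenvalues of $H$ form a closed countable set. Each real number outside this set has a neighborhood $\cj$ such that $\bk{u}{[H,iD]u}\ge c\|u\|^2$ for $u\in\Ran\one_\cj(H)$.
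\end{theorem}

This applies under (S) or (L). Indeed, $\sum_j2^j\eta(2^j)<\infty$ implies that $\jap QI^Z:\ch^2\to\ch$ is compact, hence so are $DI^Z:\ch^2\to\ch^{-1}$ and its adjoint. Moreover, the restriction of $v^Z(x^Z)$ to $X$ is a function on $X\ominus(X\cap Z)$ which tends to zero at infinity together with its image under $x\cdot\nabla$. So it may be counted as a part of $I^{X\cap Z}$.

\subsection{Asymptotic completeness}
Let $V_Z(x)=\sum_{Y\not\supset Z}v^Y(x^Y)$. The channel evolution associated to $Z$ is
\[
U^{\rm D}_Z(t)=\exp\Big(-it\Delta_Z-i\int_0^tV_Z(2sP_Z)\,ds\Big)\otimes e^{-itH_{\cs/Z}}
\quad\text{on}\quad \mathcal B_Z=L^2(Z)\otimes\ch_{\rm pp}(H_{\cs/Z}).
\]
In case (S) this is just $e^{-itH_{\ge Z}}$. If $O\in\cs$ then $\mathcal B_O$ is the space of bound states of $H$.

\begin{theorem}\label{th:ac}
Assume {\rm(S)} or {\rm(L)}. Then the wave operators
$\Omega_Z^\pm=\slim_{t\to\pm\infty}e^{itH}U_Z^{\rm D}(t)$ exist on $\mathcal B_Z$, and $\ch$ is the orthogonal direct sum
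\[
\ch=\oplus_{Z\in\cs}\Ran\Omega^\pm_Z.
\]
\end{theorem}

No assumption is made on the decay of the eigenvectors of $H_{\cs/Z}$, and threshold eigenvalues are allowed.

\subsection{Optimality}
Now let $\cx=\R^3_x\oplus\R^3_y$. We think of $x$ as the relative position of two particles and of $y$ as the position of a third one with respect to their center of mass.

\begin{definition}\label{df:an}
A unit vector $\Psi$ is an \emph{anomalous state} of $H$ if there are $t_n\to\infty$ and $d_n\to\infty$ such that
\[
\|\one_{\mathcal D_n}e^{-it_nH}\Psi\|\to1,\qquad
\mathcal D_n=\{d_n\le|x|\le\sqrt{t_n},\ t_n\le|y|\le2t_n\}.
\]
\end{definition}

In a channel with $Z\ne\cx$ (bound states included) the variable $(x,y)^Z$ stays bounded in probability, but on $\mathcal D_n$ it tends to infinity. In the free channel $x/t$ has an absolutely continuous limit distribution, but on $\mathcal D_n$ it tends to zero. Thus an anomalous state is orthogonal to every state which is asymptotic to a channel evolution. It rules out completeness for the Dollard modifier and for any other modifier with the same asymptotic velocities.

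\begin{theorem}\label{th:ce}
Let $\mu_0=\sqrt3-1$ and $\varkappa>0$. There are smooth real radial functions $V,U$ on $\R^3$ satisfying, for all $\alpha$,
\[
|\partial^\alpha V(z)|\le C_\alpha\jap z^{-\mu_0-|\alpha|},\qquad
|\partial^\alpha U(z)|\le C_\alpha\jap z^{-\mu_0-|\alpha|}\log^2(2+|z|),
\]
such that $H=\Delta_x+\Delta_y+V(x)+U(y+\varkappa x)$ on $L^2(\R^6)$ has an anomalous state.
\end{theorem}

This is an ordinary three-body Hamiltonian in Jacobi coordinates, with $\varkappa$ determined by the masses. It is also the top sector of an operator \eqref{eq:H} with all $I^Z=0$. Hence neither Theorem \ref{th:ac} nor the theorems of \cite{En,De1} extend to any $\mu<\sqrt3-1$.

The next result has no counterpart for a fixed number of particles. Let $Z=\{x=0\}$, so that $L^2(\cx)\oplus L^2(Z)=L^2(\R^3_y)\otimes(L^2(\R^3_x)\oplus\C)$. The pair may now merge into a single particle, and only this particle feels the long range force.

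\begin{theorem}\label{th:ce2}
Let $0<\nu<2$ and let $\varpi$ be a positive increasing unbounded function on $[0,\infty)$. There are smooth real radial functions $V,U,\rho$, with $\rho$ of compact support, and $e\in\R$ such that
\[
|\partial^\alpha V(z)|\le C_\alpha\jap z^{-\nu-|\alpha|},\qquad
|\partial^\alpha U(z)|\le C_\alpha\jap z^{-1-|\alpha|}\varpi(|z|)
\]
for all $\alpha$, and such that the following operator has an anomalous state:
\[
H=\Delta_y+\begin{pmatrix}\Delta_x+V(x)&-|\rho\rangle\\-\langle\rho|&e+U(y)\end{pmatrix}.
\]
\end{theorem}

For $\nu>1$ and $\varpi(r)=\log(2+r)$ the interactions are of the kind allowed in \cite[Theorem 2.31]{DaG}. So completeness does not extend to the long range class of that paper, whatever the exponent $\mu<1$.

\begin{remark}
Two points are not settled here. The first is the endpoint $\mu=\sqrt3-1$ without the logarithm of Theorem \ref{th:ce}. The second is the optimal decay of the $I^Z$ when long range forces are present: (L) requires more than (S).
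\end{remark}

\section{The asymptotic velocity}\label{s:prop}

It suffices to consider $t\to+\infty$, because the class \eqref{eq:H} is stable under complex conjugation.

\subsection{Flat functions}
A smooth real function $f(s,x)$ on $(0,\infty)\times\cx$ is called \emph{flat} if $|\partial^\alpha f|\le C_\alpha s^{1-|\alpha|}$ for $|\alpha|\ge1$ and if, for some $\kappa>0$,
\[
f(s,x)=f(s,x_Y)\quad\text{whenever } Y\in\cs \text{ and } |x^Y|\le\kappa s.
\]
Its gradient and Hessian with respect to $(s,x)$ are $f'$ and $f''$. Let $\cf$ be the set of $J\in C_c^\infty(\cx)$ such that $f_J(s,x)=sJ(x/s)$ is flat.

\begin{lemma}\label{lm:m}
{\rm(i)} There is a convex flat function $m$, smooth and homogeneous of degree one on $(\R\times\cx)\setminus\{0\}$, with $|(s,x)|\le m\le2|(s,x)|$.

{\rm(ii)} Given $J\in\cf$, one may choose $m$ such that $\pm f_J''\le Cm''$.

{\rm(iii)} $\cf$ is dense in $C_0(\cx;\R)$. If $K$ is a compact subset of an open set $\mathcal O$, some $J\in\cf$ is equal to $1$ on $K$ and supported in $\mathcal O$.
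\end{lemma}

\pf Add $\cx$ to $\cs$ if necessary and set $d_Z=\dim Z$. For small $\eps$ let the $\sigma_Z$ be independent random variables with smooth densities supported in $[1+\eps^{d_Z+1},1+2\eps^{d_Z+1}]$. Let $\Gamma(y)$ be the expectation of $\max_Z\sigma_Zy_Z$. This function is convex, increasing, and smooth where all $y_Z>0$, and $\sum_Z\partial_Z\Gamma\ge1$. Define $m=\Gamma(y)$ with $y_Z=|(s,x_Z)|$, and put $\rho=|(s,x)|$.

Call $Z$ \emph{active} at $(s,x)$ if it realizes the maximum for some value of $\sigma$. In that case $\sigma_Zy_Z\ge\rho$, hence
\begin{equation}\label{eq:active}
|x^Z|^2\le4\eps^{d_Z+1}\rho^2.
\end{equation}
In particular $m$ is smooth off the origin. Let $Z$ be active, $Z\not\subset Y$, and $E=Z\cap Y$. From $\sigma_Ey_E\le\sigma_Z\rho$ and $\sigma_E-\sigma_Z\ge\eps^{d_Z}/2$ we get $|x^E|^2\ge\eps^{d_Z}\rho^2/4$. Since $|x^E|^2\le C(|x^Z|^2+|x^Y|^2)$, \eqref{eq:active} gives $|x^Y|>\kappa\rho$ for some $\kappa=\kappa(\eps)>0$. So if $|x^Y|\le\kappa\rho$, only subspaces of $Y$ are active at $(s,x)$ and at $(s,x_Y)$. This proves (i).

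For (ii) put $v=x/s$ and, for $\zeta=(\zeta_0,\zeta_1)\in\R\times\cx$, put $w=\zeta_1-\zeta_0v$. Then
\[
f_J''(\zeta,\zeta)=s^{-1}J''(v)(w,w),\qquad
m''(\zeta,\zeta)\ge\sum_Z\partial_Z\Gamma\;y_Z''(\zeta,\zeta)\ge s^{-1}\jap v^{-3}\sum_Z\partial_Z\Gamma\;|w_Z|^2 .
\]
Only active $Z$ contribute. If $\eps$ is small and $v\in\supp J$, then by \eqref{eq:active} $J$ depends only on $v_Z$ near $v$ for each such $Z$. Hence $|J''(v)(w,w)|\le C|w_Z|^2$, and (ii) follows.

Finally, $\Phi(x)=\nabla_xm(1,x)/\partial_sm(1,x)$ is a convex combination of the $x_Z$ with $Z$ active, so $|\Phi(x)-x|\le2\sqrt\eps\jap x$. Also $\Phi(x)=\Phi(x_Y)$ if $|x^Y|<\kappa$. Thus $J_0\circ\Phi\in\cf$ for real $J_0\in C_c^\infty(\cx)$, and (iii) follows by taking $\eps$ small. \qed

\subsection{Commutators}
Commutators are understood as forms on $\ch^2$: $[A,B](u,w)=\bk{Au}{Bw}-\bk{Bu}{Aw}$ for symmetric $A,B$. For a form, $A=O(a)$ means $|A(u,w)|\le Ca\|u\|_2\|w\|_2$.

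Let $B$ and $B_Y$ be symmetric differential operators of order at most one, acting in each sector. If on $\ch_{\ge Y}$ the operator $B_Y$ involves only the variable $x_Y$, then it commutes with $I(Y)$, and so
\begin{equation}\label{eq:IB}
[I(Y),B](u,w)=\bk{I(Y)u}{(B-B_Y)w}-\bk{(B-B_Y)u}{I(Y)w}.
\end{equation}
The point is that a weight can always be put on the left of $I(Y)$, where it is controlled by $\eta$. For example, taking $B=g(Q)$ and $B_Y=g(Q_Y)$ with $g$ bounded and Lipschitz, we get
\begin{equation}\label{eq:lip}
|[H,g](u,w)|\le C\|\nabla g\|_\infty\big(\|u\|_2\|w\|+\|u\|\,\|w\|_2\big).
\end{equation}
So $R_n=(1+(H-\inf H)/n)^{-1}$ satisfies $\|[R_n,g]\|\le C\|\nabla g\|_\infty$, uniformly in $n\ge1$.

A real function $W(t,x)$, piecewise continuous in $t\ge1$, is \emph{admissible} if $|\partial_x^\alpha W|\le Ct^{-\mu-|\alpha|}$ for $|\alpha|\le2$. In case (S) only $W=0$ will occur, and all terms containing $\mu$ should be omitted. Let $U(t)$ be the propagator of $H+W$ with $U(1)=1$, and let $\psi(t)=U(t)\psi$. The \emph{regularized solution} $u(t)=R_n\psi(t)$ is bounded and continuous in $\ch^2$, and
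\begin{equation}\label{eq:reg}
\|i\dot u-(H+W)u\|\le Ct^{-1-\mu}\|\psi\| .
\end{equation}
The same commutator bound gives $\|(1-R_n)\psi(t)\|\le\|(1-R_n)\psi(t_0)\|+Ct_0^{-\mu}\|\psi\|$ for $t\ge t_0$. Hence
\begin{equation}\label{eq:tight}
\lim_{n\to\infty}\limsup_{t\to\infty}\|(1-R_n)\psi(t)\|=0.
\end{equation}

We write $\bD A=\partial_tA+i[H+W,A]$. Let $s=t^\delta$, where either $\delta=1$ or, in case (L), $\delta=2/(2+\mu)$. With $\xi=(\dot s,2P)$ and $f$ flat, define
\[
b_f=\tfrac12(f'\cdot\xi+\xi\cdot f'),\qquad c_f=\xi\cdot f''\xi,
\]
where in the sector $X$ we use the restriction of $f$ to $(0,\infty)\times X$. Note that $b_f=\partial_tf+i[\Delta,f]$.

\begin{lemma}\label{lm:Db}
We have $\bD b_f=c_f+O(\epsilon(t))$, where $\epsilon(t)=\eta(\kappa t)+t^{-1-\mu}+t^{-3}$ if $\delta=1$ and $\epsilon(t)=t^{\delta-2}$ if $\delta=2/(2+\mu)$. If $f$ is convex then $\int_1^\infty c_f(u,u)\,dt\le C\|\psi\|^2$ for regularized solutions. The constants depend on $f$ only through the constants in the definition of flatness.
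\end{lemma}

\pf A direct computation gives $\partial_tb_f+i[\Delta,b_f]=c_f+\ddot s\,\partial_sf-\Delta^2f$, and $\Delta^2f=O(s^{-3})$. In \eqref{eq:IB} take for $B_Y$ the operator associated to $f(s,x_Y)$. The coefficients of $b_f-B_Y$ are bounded and vanish for $|x^Y|<\kappa s$, so $[I(Y),b_f]=O(\eta(\kappa s))$.

By flatness $\nabla_xf\in X$ at the points of $X\in\cs$. Hence in every sector $i[v^Y,b_f]=-2\nabla_xf\cdot\nabla v^Y$, with gradients taken in $\cx$. This vanishes for $|x^Y|<\kappa s$ and is $O(s^{-1-\mu})$ elsewhere. Finally $[W,b_f]=O(t^{-1-\mu})$. If $\delta=2/(2+\mu)$ then $s^{-1-\mu}=t^{\delta-2}$, which dominates all the other errors.

In both cases $\epsilon$ is integrable. The last assertions follow by integrating the derivative of the bounded function $\bk u{b_fu}$ and using \eqref{eq:reg}. \qed

\subsection{Asymptotic clustering}

\begin{proposition}\label{pr:ds}
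Let $Z\in\cs$ and let $J\in\cf$ have support disjoint from all $Y\in\cs$ with $Y\not\supset Z$. Let $W$ be admissible and equal to $V_Z$ for $x/t$ near $\supp J$. If $U(t)$ is the propagator of $H_{\ge Z}+W$ on $\ch_{\ge Z}$, then $U(t)^*J(Q/t)e^{-itH}$ and its adjoint converge strongly.
\end{proposition}

\pf Take $s=t$, $f=f_J$, and $m$ as in Lemma \ref{lm:m}(ii). Let $u_1=R_ne^{-itH}\psi_1$ and $u_2=R'_{n'}U(t)\psi_2$, where $R'_{n'}$ is built from $H_{\ge Z}$. On $\ch^2_{\ge Z}$ we have
\[
H-(H_{\ge Z}+W)=V_Z-W+\textstyle\sum_{Y\not\supset Z}I(Y).
\]
On the support of $f$ we have $V_Z=W$ and, after decreasing $\kappa$, $|x^Y|\ge\kappa t$ for $Y\not\supset Z$. In particular $f$ and $b_f$ map into $\ch_{\ge Z}$. Lemma \ref{lm:Db}, \eqref{eq:IB} and \eqref{eq:reg} now give
\begin{align*}
\big|\tfrac d{dt}\bk{u_2}{b_fu_1}\big|&\le Cc_m(u_1,u_1)^{1/2}c_m(u_2,u_2)^{1/2}+C\epsilon(t)\|\psi_1\|\|\psi_2\|,\\
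\big|\tfrac d{dt}\bk{u_2}{fu_1}-\bk{u_2}{b_fu_1}\big|&\le Ct\epsilon(t)\|\psi_1\|\|\psi_2\|.
\end{align*}
By the first bound and the Cauchy--Schwarz inequality, $B(t)=U(t)^*R'_{n'}b_fR_ne^{-itH}$ and its adjoint satisfy the strong Cauchy criterion. Since $t\epsilon(t)\to0$, the second bound shows that $U(t)^*R'_{n'}J(Q/t)R_ne^{-itH}$ differs from the Ces\`aro mean of $B$ by $o(1)$ in norm. So this operator and its adjoint converge strongly too.

We may let $n'\to\infty$ because $J(Q/t)R_n:\ch\to\ch^2$ is uniformly bounded, and then $n\to\infty$ by \eqref{eq:tight}. For the adjoint we take the two limits in the opposite order. \qed

\begin{corollary}\label{co:vel}
There is a spectral measure $E$ on $\cx$, with $E(\cx)=1$ and supported by $\bigcup_{X\in\cs}X$, such that $\slim e^{itH}g(Q/t)e^{-itH}=\int g\,dE$ for all $g\in C_0(\cx)$.
\end{corollary}

\pf Proposition \ref{pr:ds} with $Z=\min\cs$ and $W=0$ gives the limit for $g\in\cf$, hence for $g\in C_0(\cx)$. The limit is a morphism in $g$, and it vanishes if $g=0$ on $\bigcup X$. Let $g\in C_c^\infty$ with $g(0)=1$ and let $\psi\in\ch^2$. By \eqref{eq:lip}, the expectation of $g(Q/LT)$ in the state $e^{-itH}\psi$ changes by at most $C/L$ between $t=0$ and $t=T$. Letting $T\to\infty$ and then $L\to\infty$ we get $E(\cx)=1$. \qed

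\section{Slow states and completeness}\label{s:ac}

A family $\psi(t)$ is called \emph{$Z$-slow} if $\|\one_{\{|x^Z|\ge\eps t\}}\psi(t)\|\to0$ for all $\eps>0$. If it is also bounded in $\ch^2$ then, by interpolation, the same holds for its gradient.

\subsection{Time independent Hamiltonians}

\begin{proposition}\label{pr:slow0}
If $e^{-itH}\psi$ is $O$-slow then $\psi\in\ch_{\rm pp}(H)$.
\end{proposition}

\pf Such vectors form a closed subspace which is invariant under $e^{-itH}$, hence under the spectral projections of $H$. By Theorem \ref{th:mourre} it suffices to show that $\psi=0$ if $\psi=\one_\cj(H)\psi$, where $\cj$ is a bounded interval on which the strict Mourre estimate holds.

Let $G$ be smooth and convex, with $G(r)=r^2/2$ for $r\le1$ and $G'$ constant for $r\ge2$. Set $g_L(x)=L^2G(|x|/L)$, $g_\infty(x)=|x|^2/2$ and $B_L=i[\Delta,g_L]$, so that $B_\infty=4D$. Use \eqref{eq:IB} with $B_Y=i[\Delta,g_L(Q_Y)]$. The coefficients of $B_L-B_Y$ are $O(\jap{x^Y})$, and those of $[\Delta,B_L]$ and $[v^Y,B_L]$ are bounded, uniformly in $1\le L\le\infty$. On $\{|x|<L\}$ they all coincide with the coefficients for $L=\infty$. Hence
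\[
\big|([H,iB_L]-4[H,iD])(u,u)\big|\le C\|u\|_2\big(\|\one_{\{|x|\ge L\}}u\|+\|\one_{\{|x|\ge L\}}\nabla u\|\big).
\]
Take $u=e^{-itH}\psi$ and $L=\eps T$, and average over $T\le t\le2T$. Since $|\bk u{B_Lu}|\le CL$, we obtain $4c\|\psi\|^2\le C\eps+o(1)$ as $T\to\infty$. Thus $\psi=0$. \qed

\subsection{Time dependent perturbations}
The next result is the many-body version of the main step of \cite{De1}. It is the only place where $\mu>\sqrt3-1$ is needed.

\begin{proposition}\label{pr:slow}
Assume {\rm(L)} and let $Z=\min\cs$. Let $W_1,W_2$ be admissible and equal for $x\in Z$, and let $U_j$ be the propagator of $H+W_j$. If $\psi(t)=U_1(t)\psi$ is $Z$-slow then $U_2(t)^*\psi(t)$ converges.
\end{proposition}

\pf Let $\delta=2/(2+\mu)$, so that $2/3<\delta<\mu$. Take the function $m$ of Lemma \ref{lm:m} for the semilattice $\cs/Z$ and regard it as a function of $(s,x^Z)$; it is flat for $\cs$. Put $r=m(t^\delta,Q^Z)$, $b=b_m$ and $c=c_m\ge0$. The regularized solution $u=R_n\psi(t)$ is $Z$-slow because $\|[R_n,g(Q^Z/t)]\|\le C/t$ for bounded Lipschitz $g$. In steps (i) and (ii), $u$ may be any $Z$-slow regularized solution, for any admissible $W$.

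(i) \emph{There are $t_j\to\infty$ such that $\|bu(t_j)\|\to0$.} With $G$ as above, the functions $f=LG(m/L)$ are convex and flat uniformly in $L\ge1$, and $f''\ge L^{-1}m'\otimes m'$ where $m\le L$. Since $m'\cdot\xi-b$ is a function of size $O(t^{-\delta})$, Lemma \ref{lm:Db} gives
\[
\int_T^{2T}\|\one_{\{m\le L\}}bu\|^2dt\le CL+o(T).
\]
For $L=\eps T$ the remaining part $\one_{\{m>L\}}bu$ tends to zero because $u$ is slow. So the mean of $\|bu\|^2$ over $[T,2T]$ tends to zero.

(ii) \emph{For $t\ge t_0$ we have}
\begin{equation}\label{eq:bplus}
\bk u{b_+u}\le Ct^{\delta-1}\log^4t,\qquad b_+=\max(b,0),
\end{equation}
\emph{where $C,t_0$ depend only on $H$, $n$, $\|\psi\|$ and the bounds on $W$.}

Let $g(x)=\pi^{-1/4}e^{-x^2/2}$ and $F(x)=\int_{-\infty}^xg^2$. Let $a=\lambda b-k$ with constants $k\in\R$ and $0<\lambda\le t^\delta$. Each derivative of a coefficient of $b$ or $c$ gains a factor $t^{-\delta}$. Hence, as operators $\ch^2\to\ch$, the commutators $[\Delta,b]$ and $[b,[b,c]]$ are $O(t^{-\delta})$ and $O(t^{-3\delta})$ respectively. The first bound and Gronwall's lemma give $\|e^{i\tau a}\|_{\ch^2\to\ch^2}\le Ce^{C|\tau|}$. The second shows that $K(\sigma)=\lambda e^{i\sigma a}ce^{-i\sigma a}$ satisfies
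\begin{equation}\label{eq:second}
K(\sigma)+K(-\sigma)-2K(0)=O\big(\sigma^2e^{C|\sigma|}\lambda^3t^{-3\delta}\big).
\end{equation}
Write $g(x)=\int\hat g(\tau)e^{i\tau x}d\tau$, and similarly for $F'$; both transforms are Gaussians. Duhamel's formula and Lemma \ref{lm:Db} give
\[
\bD F(a)=\int\widehat{F'}(\tau)\int_{-1/2}^{1/2}e^{i\tau a/2}K(\theta\tau)e^{i\tau a/2}\,d\theta\,d\tau+O(\lambda t^{\delta-2}).
\]
On the other hand,
\[
0\le\lambda g(a)c\,g(a)=\iint\hat g(\tau_1)\hat g(\tau_2)\,e^{i(\tau_1+\tau_2)a/2}K\big(\tfrac{\tau_1-\tau_2}2\big)e^{i(\tau_1+\tau_2)a/2}\,d\tau_1d\tau_2 .
\]
By symmetry and \eqref{eq:second} we may replace $K(\cdot)$ by $K(0)$ in both integrals, at the cost of $O(\lambda^3t^{-3\delta})$. The integrals then coincide, because $\hat g*\hat g=\widehat{F'}$. Using \eqref{eq:reg} we conclude that
\[
\tfrac d{dt}\bk u{F(a)u}\ge-C\big(\lambda t^{\delta-2}+\lambda^3t^{-3\delta}+t^{-1-\mu}\big).
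\]
Now fix a large $t$ and $\beta\in[t^{\delta-1},t^{1-\delta}]$. Take $k=\log t$ and $\lambda=k/\beta$, and integrate from $t$ to $t_j\to\infty$. Since $F(\lambda b-k)\ge1/2$ for $b\ge\beta$, step (i) gives
\[
\|\one_{\{b\ge\beta\}}u(t)\|^2\le C\big(F(-k)+\lambda t^{\delta-1}+\lambda^3t^{1-3\delta}+t^{-\mu}\big)\le C\beta^{-1}t^{\delta-1}\log^3t .
\]
Here we used $\delta>2/3$ and $2-2\delta\le\mu$. Integrate this over $\beta$. The values $\beta<t^{\delta-1}$ and $\beta>t^{1-\delta}$ contribute at most $t^{\delta-1}(\|u\|^2+\|bu\|^2)$. This proves \eqref{eq:bplus}.

(iii) \emph{Localization.} Fix $\delta'\in(\delta,\mu)$ and put $\ell=Lt^{\delta'}$ with $L\ge1$. Let $\chi$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, with $\chi'=-\zeta^2$ and $\zeta$ smooth. Set $\chi_t=\chi(r/\ell)$ and $\zeta_t=\zeta(r/\ell)$. By \eqref{eq:IB} and flatness,
\[
\bD\chi_t=\ell^{-1}\zeta_t(\delta'r/t-b)\zeta_t+O(t^{\delta-2}).
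\]
Let $\beta=t^{\delta-1}$ and $h(x)=\big(\frac12(x+\sqrt{x^2+\beta^2})\big)^{1/2}$, so that $x_+\le h(x)^2\le x_++\beta$. We have $h(x)=\beta^{1/2}h_0(x/\beta)$, where $h_0'$ is a symbol of order $-1/2$ and so has an integrable Fourier transform. Therefore
\[
\|[h(b),\zeta_t]\|\le C\beta^{-1/2}\|[b,\zeta_t]\|\le C\beta^{-1/2}t^{-\delta'}\le C\beta^{1/2}.
\]
The forms $A=\ell^{-1}\zeta_th(b)^2\zeta_t$ and $M=A+\ell^{-1}\zeta_t(\delta'r/t-b)\zeta_t$ are nonnegative, and $\bD\chi_t=M-A+O(t^{\delta-2})$. By \eqref{eq:bplus}, $A(u,u)\le Ct^{\delta-\delta'-1}\log^4t$, which is integrable. Integrating the derivative of $\bk u{\chi_tu}$ we then get
\begin{equation}\label{eq:flux}
\int_{t_0}^\infty\big(A(u,u)+M(u,u)\big)\,dt\le C,
\end{equation}
with $C$ as in (ii). We also see that the derivative of $\bk u{(1-\chi_t)u}$ is bounded from above by an integrable function independent of $L$. Given $\eps>0$, choose first a large initial time and then a large $L$. We obtain $\|(1-\chi_t)u(t)\|\le\eps$ for all large $t$.

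(iv) \emph{Convergence.} Let $\psi^T(t)$ be equal to $U_2(t)U_2(T)^*\psi(T)$ for $t\le T$ and to $\psi(t)$ for $t\ge T$. This is a $Z$-slow solution for the admissible potential equal to $W_2$ before $T$ and to $W_1$ after $T$. Hence \eqref{eq:flux} holds for $w=R_n\psi^T$, uniformly in $T$. On the support of $\chi_t$ we have $|W_1-W_2|\le C\ell t^{-1-\mu}$. So for $t\le T$,
\[
\big|\tfrac d{dt}\bk w{\chi_tu}\big|\le M(w,w)^{\frac12}M(u,u)^{\frac12}+A(w,w)^{\frac12}A(u,u)^{\frac12}+Ct^{\delta-2}+CLt^{\delta'-1-\mu}.
\]
Since $\delta'<\mu$, it follows that $\bk{w(t)}{\chi_tu(t)}-\bk{u(T)}{\chi_Tu(T)}\to0$ as $t\to\infty$, uniformly in $T\ge t$. We remove $\chi_t$ and $\chi_T$ by (iii), and $R_n$ by \eqref{eq:tight}; in both cases only the smallness on $\psi(t)$ and $\psi(T)$ is used. The result is
\[
\bk{U_2(T)^*\psi(T)}{U_2(t)^*\psi(t)}=\bk{\psi^T(t)}{\psi(t)}\to\|\psi\|^2\qquad(T\ge t\to\infty),
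\]
which is the Cauchy criterion. \qed

\subsection{Proof of Theorem \ref{th:ac}}
The sets $Z^\circ=Z\setminus\bigcup_{Y\not\supset Z}Y$ form a partition of $\bigcup_{X\in\cs}X$, and $Z^\circ$ is open and of full measure in $Z$. By Corollary \ref{co:vel} it suffices to prove the following for each compact $K\subset Z^\circ$: \emph{$\Omega_Z^+$ exists on $\one_K(2P_Z)\mathcal B_Z$ and maps this space onto $\Ran E(K)$.}

Choose $J\in\cf$ equal to $1$ on $K$, and $\tilde J\in C_c^\infty(\cx)$ real and equal to $1$ near $\supp J$, both with support disjoint from all $Y\not\supset Z$. Then $W=\tilde J(x/t)V_Z(x)$ and $W_0(t,x)=W(t,x_Z)$ are admissible. Let $U$ and $U_0$ be the propagators of $H_{\ge Z}+W$ and $H_{\ge Z}+W_0$. We have $U_0(t)=u_0(t)\otimes e^{-i(t-1)H_{\cs/Z}}$, where $u_0$ is generated by $\Delta_Z+W_0$ on $L^2(Z)$.

Let $u_1(t)$ be generated by $\Delta_Z+W_0(t,2tP)$. We recall the standard comparison of $u_0$ and $u_1$, cf.\ \cite[Ch.~3]{DeG}. For Schwartz $f$ and $j=0,1$, the Heisenberg equation gives $\|(Q-2tP)u_j(t)f\|=O(t^{1-\mu})$. Differentiating $W_0(t,\theta Q+2(1-\theta)tP)$ in $\theta$ gives
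\[
\|(W_0(t,Q)-W_0(t,2tP))f\|\le Ct^{-1-\mu}\big(\|(Q-2tP)f\|+\|f\|\big).
\]
As $2\mu>1$, Cook's argument shows that $u_0^*u_1$ and $u_1^*u_0$ converge strongly. Moreover $u_1(t)^*g(Q/t)u_1(t)\to g(2P)$ strongly for $g\in C_0(Z)$. In case (S) all this is trivial, apart from the last well known fact. Put $U_1(t)=u_1(t)\otimes e^{-itH_{\cs/Z}}$. On $\Ran\one_K(2P_Z)$ this differs from $U_Z^{\rm D}(t)$ by a time independent unitary function of $P_Z$. Below, $\sim$ means that the difference tends to zero in norm.

Let $\phi\in\one_K(2P_Z)\mathcal B_Z$. Then $U_Z^{\rm D}(t)\phi$ is $Z$-slow and $U^{\rm D}_Z(t)\phi\sim g(Q/t)U_Z^{\rm D}(t)\phi$ for each $g\in C_0(\cx)$ equal to $1$ on $K$. Applying successively the above comparison, Proposition \ref{pr:slow} for $\cs_{\ge Z}$, and Proposition \ref{pr:ds}, we find vectors such that
\[
U_Z^{\rm D}(t)\phi\sim U_0(t)\phi'\sim U(t)\phi''\sim J(Q/t)U(t)\phi''\sim e^{-itH}\psi .
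\]
So $\Omega_Z^+\phi=\psi$ exists, and $\psi\in\Ran E(K)$.

Conversely, if $\psi\in\Ran E(K)$ then $e^{-itH}\psi$ is $Z$-slow, and the same three results give
\[
e^{-itH}\psi\sim J(Q/t)e^{-itH}\psi\sim U(t)\phi''\sim U_0(t)\phi'\sim U_1(t)\phi .
\]
The factor $u_1(t)$ does not affect $x^Z$, so $(1\otimes e^{-itH_{\cs/Z}})\phi$ is $Z$-slow. Proposition \ref{pr:slow0} for $H_{\cs/Z}$, applied to the components of $\phi$ in an orthonormal basis of $L^2(Z)$, gives $\phi\in\mathcal B_Z$. Since the asymptotic velocity lies in $K$, we have $\phi=\one_K(2P_Z)\phi$. Hence $\psi\in\Omega_Z^+\one_K(2P_Z)\mathcal B_Z$. \qed

\section{Anomalous states}\label{s:ce}

The notations of this section are independent of those of Sections \ref{s:prop} and \ref{s:ac}. We fix $0<\nu<2$. In the sector of angular momentum $\ell$ we identify $\Delta+V$ with $-\partial_r^2+V+\ell(\ell+1)r^{-2}$ on $L^2(0,\infty)$.

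\subsection{A remote well}
We call $(V,\phi)$ a \emph{zero mode pair} if $V$ is smooth, real, radial and equal to $r^{-\nu}$ for large $r$, if $\phi$ is a real normalized radial eigenfunction of $\Delta+V$ with eigenvalue zero, and if zero is not an eigenvalue in the sectors $\ell=1,2$. Such pairs exist. Take a smooth positive radial $\phi$ on $\R^3$ which for large $r$ is the decaying solution of $(\Delta+r^{-\nu})\phi=0$, and set $V=-\Delta\phi/\phi$; then $\phi$ is the ground state.

Fix a pair and a number $a\ge1$ such that $V=r^{-\nu}$ for $r\ge a$. We may assume $\phi>0$ on $[a,\infty)$. We shall modify $V$ in a way depending on a parameter $b\to\infty$. Constants are independent of $b$, and for functions $o(1)$ refers to the $L^2$ norm.

Fix a smooth function $\omega$ with values in $[-1,1]$, equal to $1$ on $(-\infty,1]$ and to $-1$ on $[2,\infty)$, whose only zero is a simple zero at $3/2$. For $R\ge b^2$ put
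\[
q(r)=r^{-\nu}\omega(r/b)\,\omega(r/R),\qquad r_0=\tfrac32b,\quad r_1=\tfrac32R,\quad\gamma=b^{\nu/2-1},\quad T=R^{1+\nu/2}.
\]
Thus $q$ has a well $[r_0,r_1]$ between two barriers. On the well let $k=\max(|q|^{1/2},r^{-(1+\nu)/3})$, and put $k_j=k(r_j)$. Then $\int_{r_0}^{r_1}k^{-1}\asymp T$ and $\int_{r_0}^{r_1}r^{-2}k^{-1}\asymp\gamma$. We consider real solutions of
\begin{equation}\label{eq:ode}
u''=(q+lr^{-2}-E)u,\qquad 0\le l\le6,\qquad E\in\cj:=[-\sqrt\gamma/T,\sqrt\gamma/T].
\end{equation}
Their amplitude is $\ca_u(r)=(ku^2+k^{-1}u'^2)^{1/2}$, and we abbreviate $\ca_u=\ca_u(r_0)$. In the barriers we use the following elementary fact:
\begin{equation}\label{eq:cosh}
\parbox{0.84\textwidth}{if $u>0$ is monotone and $u''\ge\kappa^2u$ on an interval of length $L$, then the larger end value of $u$ is at least $\cosh\kappa L$ times the smaller one.}
\end{equation}

\begin{lemma}\label{lm:wkb}
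For large $b$ the following holds, with constants depending only on $\nu$ and $\omega$.

{\rm(i)} $\ca_u(r)\asymp\ca_u$ on $[r_0,r_1]$, and
$\int_{r_0}^{r_1}u^2\asymp\int_{R/4}^{R/2}u^2\asymp T\ca_u^2$, $\ \int_{r_0}^{r_1}r^{-2}u^2\asymp\gamma\ca_u^2$.

{\rm(ii)} If $uu'\le0$ at $4R$, then $|u|\le C\ca_uk_1^{-1/2}e^{-ck_1(r-r_1)}$ on $[r_1,4R]$ and $u'(4R)=O(R^{-\infty})\ca_u$. If $v\ne0$ is a solution with $l=E=0$ and $vv'\le0$ at $4R$, then for some $\beta\in\R$
\[
|u-\beta v|\le C\sqrt\gamma\,\ca_uk^{-1/2}\quad\text{on }[r_0,r_1].
\]
\end{lemma}

\pf First let $l=E=0$. Within distance $1/k_j$ of $r_j$ we have $|q|\le Ck_j^2$, so Gronwall's lemma applies. On the rest of the well $k\asymp|q|^{1/2}$, $|q'|\le C|q|^{3/2}$ and $\int|q|^{-1/4}\big|(|q|^{-1/4})''\big|\,dr\le C$. In the variable $\int|q|^{1/2}dr$, the function $|q|^{1/4}u$ therefore solves the harmonic oscillator equation with an integrable perturbation (the Liouville--Green transformation). This gives $\ca_u(r)\asymp\ca_u$.

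In general, take solutions $v,\tilde v$ with $l=E=0$, with amplitude $1$ and Wronskian $1$. Write $(u,u')=\alpha(v,v')+\tilde\alpha(\tilde v,\tilde v')$. Since $\int_{r_0}^{r_1}(|E|+r^{-2})k^{-1}\le C\sqrt\gamma$, the coefficients $\alpha,\tilde\alpha$ vary by $O(\sqrt\gamma\,\ca_u)$ over the well. Now (i) follows, the lower bounds because $u$ oscillates many times in $[2b,4b]$ and in $[R/4,R/2]$.

On $[r_1+1/k_1,4R]$ we have $q-|E|\ge ck_1^2$. If $uu'\le0$ at $4R$, then $|u|$ is convex and decreasing there, and \eqref{eq:cosh} gives the decay in (ii). Finally take for $v$ the given solution, normalized. Integrating the derivative of the Wronskian from $4R$ to $r_1$ gives
\[
|\tilde\alpha(r_1)|\le C\big((|E|+R^{-2})k_1^{-2}+O(R^{-\infty})\big)\ca_u\le C\sqrt\gamma\,\ca_u,
\]
and we take $\beta=\alpha(r_1)$. \qed

\medskip
Let $p,w$ be the solutions of $u''=qu$ on $[a,\infty)$ such that
\[
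p(a)=\phi(a),\quad p(r_0)=0,\qquad w(a)=0,\quad w'(a)=1/\phi(a).
\]
They do not depend on $R$ for $r\le R$, and $pw'-p'w=1$. On $[a,r_0]$, $p$ decreases and $w$ increases. By \eqref{eq:cosh} and convexity,
\begin{equation}\label{eq:pw}
p\le Ce^{-cr^{1-\nu/2}},\qquad w\le Cw(r_0)e^{-ck_0(r_0-r)},\qquad pw\le r\qquad\text{on }[a,r_0].
\end{equation}
The first bound implies that $p\to\phi$ locally in $C^\infty$ and $\|p-\phi\|_{L^2(a,r_0)}\to0$. Integrating the equation over $[r_0-1/k_0,r_0]$ gives $w'(r_0)\le Ck_0w(r_0)$. Together with $|p'(r_0)|w(r_0)=1$ and \eqref{eq:cosh} on $[b/2,b]$, this yields
\[
A:=\ca_w\asymp k_0^{1/2}w(r_0),\qquad\ca_p\asymp1/A,\qquad A\ge e^{c/\gamma}.
\]
Define $R_*$, $\sigma$ and $v$ by
\[
R_*^{1+\nu/2}=\gamma^4A^2,\qquad\sigma=(\gamma A)^{-2},\qquad v=p-\sigma w.
\]
\emph{We choose $R\in[R_*,10R_*]$ such that $v$ decays at infinity.} This is possible. Indeed, the Pr\"ufer angle at $r_0$ of the decaying solution is continuous in $R$. By Sturm comparison, the number of zeros of this solution in $(r_0,\infty)$ increases by at least $cR_*^{1-\nu/2}$ when $R$ goes from $R_*$ to $10R_*$. So the angle takes every value modulo $\pi$. With this choice,
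\begin{equation}\label{eq:scales}
\sigma\asymp\gamma^2/T,\qquad\ca_v\asymp\sigma A\asymp T^{-1/2},\qquad\ca_p\asymp\gamma^2T^{-1/2},\qquad 1/\gamma\le C\log R .
\end{equation}
By Lemma \ref{lm:wkb}, $B:=\|v\|_{L^2(r_0,r_1)}\asymp1$, with constants depending only on $\nu$ and $\omega$. Let $\chi=B^{-1}\one_{[r_0,r_1]}v$.

Fix smooth cutoffs $\vartheta,\zeta$ with $\vartheta=0$ on $[0,a]$, $\vartheta=1$ on $[a+1,\infty)$, $\zeta=1$ on $[0,1/2]$ and $\zeta=0$ on $[1,\infty)$. Set
\[
\psi=\phi+\vartheta(v-\phi),\qquad
\tilde V=\begin{cases}V&r\le a,\\ \psi''/\psi&a\le r\le a+1,\\ q&r\ge a+1.\end{cases}
\]
Then $\tilde V$ is smooth, and $\tilde V-V\to0$ uniformly and in $C^\infty([a,a+1])$. The operator $\tilde h=\Delta+\tilde V$ satisfies $\tilde h\psi=0$. By \eqref{eq:pw} and Lemma \ref{lm:wkb}, $\psi=\phi+B\chi+o(1)$. So with $\theta=1/\|\psi\|$ and $\psi_0=\theta\psi$ we have
\begin{equation}\label{eq:psi0}
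\psi_0=\theta\phi+\sqrt{1-\theta^2}\,\chi+o(1),\qquad\psi_0=\theta\phi\ \text{ on }[0,a],\qquad0<\theta_0\le\theta\le\theta_1<1,
\end{equation}
where $\theta_0,\theta_1$ depend only on $\nu$ and $\omega$.

The old state survives as the quasimode $\tilde\phi=\zeta(r/R)(\psi+\sigma\vartheta w)$, which is equal to $\zeta(r/R)p$ for $r\ge a+1$. It satisfies
\begin{equation}\label{eq:quasi}
\tilde\phi=\phi+o(1),\qquad\|\tilde h\tilde\phi\|\le C\sigma,\qquad\bk\phi{\tilde h\tilde\phi}=-\sigma(1+o(1)).
\end{equation}
Indeed, $\tilde h\tilde\phi$ has two parts. One is supported in $[R/2,R]$ and has norm at most $CT^{-1/2}\ca_p\le C\sigma$. The other is $\sigma\tilde h(\vartheta w)$ on $[a,a+1]$, and $\int_a^{a+1}\phi\,\tilde h(\vartheta w)\to\phi'w-\phi w'=-1$.

\subsection{The spectrum near zero}
Let $\hat h$ be the operator $\tilde h$ on the ball $r<4R$, with the Robin condition satisfied by $v$ at $4R$.

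\begin{proposition}\label{pr:spec}
For large $b$, $(\tilde V,\psi_0)$ is a zero mode pair and the following holds.

{\rm(i)} In the sector $\ell=0$, $\hat h$ has exactly two eigenvalues in $\cj$, namely $0$ and $-\lambda$ with $\lambda\asymp\gamma^2/T$. The second one has the normalized eigenfunction $\psi_1=\sqrt{1-\theta^2}\,\phi-\theta\chi+o(1)$.

{\rm(ii)} For $\ell=1,2$ the radial operator has exactly one eigenvalue $E_\ell$ in $\cj$. We have $E_\ell\asymp\gamma/T$, and the normalized eigenfunction is $\chi+o(1)$.
\end{proposition}

\pf We allow any Robin condition $u'=-\beta u$ with $\beta\ge0$ at $4R$; all estimates will be uniform in $\beta$.

\emph{Shape of the eigenfunctions.} Let $u$ be a normalized eigenfunction with $\ell\le2$ and eigenvalue $E\in\cj$. By Lemma \ref{lm:wkb}, $\ca_u\le CT^{-1/2}$, and on $[r_0,4R]$ the function $u$ is a multiple of $\chi$ up to $o(1)$. On $[a+1,r_0]$ we have $|u|''\ge(q-|E|)|u|$, so the maximum principle gives
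\[
|u|\le C|u(a+1)|\,p+|u(r_0)|+r_0^2|E|\max_{[a+1,r_0]}|u|,\quad\text{hence}\quad|u|\le Cp+Cb^2T^{-1/2}.
\]
Thus the restrictions of $u$ to $[0,r_0]$ are relatively compact in $L^2$ as $b\to\infty$. Each limit point is a zero energy solution for $V$ which is square integrable. It is therefore a multiple of $\phi$ if $\ell=0$, and zero if $\ell=1,2$. By orthogonality, $\cj$ contains at most two eigenvalues for $\ell=0$ and at most one for $\ell=1,2$.

\emph{Proof of} (i). Zero is an eigenvalue, with eigenfunction $\psi_0$. Since $\sigma=o(\sqrt\gamma/T)$, \eqref{eq:quasi} shows that $\phi$ is within $o(1)$ of the spectral subspace of $\cj$. So this subspace has dimension two, and it contains a normalized eigenfunction $\psi_1=(1-\theta^2)^{-1/2}(\phi-\theta\psi_0)+o(1)$. Its eigenvalue is
\[
\bk{\psi_1}{\hat h\tilde\phi}/\bk{\psi_1}{\tilde\phi}=-\sigma(1-\theta^2)^{-1}(1+o(1)),
\]
by \eqref{eq:quasi} and $\bk{\psi_0}{\hat h\tilde\phi}=0$.

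\emph{Proof of} (ii). Consider \eqref{eq:ode} on $[a,4R]$ with $u(a)=0$ and the Robin condition at $4R$. Let $u$ be a normalized eigenfunction with $E\in\cj$. On $[a,r_0]$ the function $z=u/w$ satisfies $(w^2z')'=(lr^{-2}-E)w^2z$. Suppose $z(a)>0$. As long as $z>0$ we have $z'(r)\ge-|E|r_0\max_{[a,r]}z$. Since $|E|r_0^2\to0$, $z$ stays positive and $\max z\le2z(r_0)\le C\ca_u/A$. Hence
\[
|u|\le C\sigma w\ \text{ on }[a,r_0],\qquad|u'(a)|\le C\sigma .
\]
In particular $u=\chi+o(1)$ after a change of sign. Green's formula gives
\[
E\int_a^{4R}uv=l\int_a^{4R}r^{-2}uv+O(\sigma).
\]
The integral on the left is $B+o(1)$. On the right, the well contributes a term $\asymp\gamma/T$ by Lemma \ref{lm:wkb}, and $[r_1,4R]$ contributes $O(R^{-2})=o(\gamma/T)$. By \eqref{eq:pw} the interval $[a,r_0]$ contributes at most
\[
C\sigma\int_a^{r_0}r^{-2}w(p+\sigma w)\le C\sigma\log b+CT^{-1}(bk_0)^{-2}=o(\gamma/T).
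\]
So every eigenvalue in $\cj$ is $O(\gamma/T)$, and it is $\asymp\gamma/T$ if $l=2$ or $l=6$.

For $l=0$ there is such an eigenvalue, because $\zeta(r/4R)(v-\zeta(r/R)p)$ has norm $\asymp1$ and solves the equation with $E=0$ up to $O(\sigma)$. By continuity in $l$ this eigenvalue cannot leave $\cj$, so there is one for $l=2$ and for $l=6$. The corresponding $\vartheta u$ is a quasimode on $[0,4R]$ for $\ell=1$, respectively $\ell=2$, with error $O(\sigma)=o(\gamma/T)$. This proves (ii), for every $\beta\ge0$.

Finally, a zero mode of $\tilde h$ with $\ell=1,2$ would satisfy a Robin condition with $\beta>0$ at $4R$, contradicting (ii). \qed

\medskip
Let $\Pi$ be the projection on the span of $\psi_0,\psi_1$ (restricted to the ball), and let $G=\hat h^{-1}(1-\Pi)$ on the sectors $\ell\le2$. Then $\Pi=\proj\phi+\proj\chi+o(1)$ and $\|G\|\le CT/\gamma$. For $\ell=1$ the radial part of $G$ is $E_1^{-1}(\proj\chi+o(1))$. Since $\bk\chi{r\chi}\asymp R$ and $\bk\phi{r\chi}=o(R)$, for each unit vector $n$ we get
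\begin{equation}\label{eq:stark}
\Pi(n\cdot x)G(n\cdot x)\Pi=\Lambda\big(\proj\chi+o(1)\big),\qquad\Lambda=\frac{\bk\chi{r\chi}^2}{3E_1}\asymp\frac{R^2T}\gamma .
\end{equation}
The left side does not depend on $n$.

\emph{The functions $\psi_j$, $Gx_i\psi_j$ and $Gx_kGx_i\psi_j$ are $O(R^{-\infty})$ in $H^1(\{2R<r<4R\})$.} Indeed, let $(\hat h-E)u=u_1$ with $E\in\cj$, and let $\eta$ be a cutoff supported in $r>1.6R$ with $|\eta'|\le C/R$. Then
\[
\|(\eta u)'\|^2+cR^{-\nu}\|\eta u\|^2\le|\bk{\eta u_1}{\eta u}|+\|\eta'u\|^2 .
\]
If $\eta u_1=O(R^{-\infty})$, this gains a factor $R^{\nu/2-1}$. It suffices to iterate with nested cutoffs, for the three families in turn.

\subsection{The transfer}\label{ss:transfer}
Now let $\nu=\mu_0$, so that $T^\nu=R$. Let $(V,\phi)$ be a zero mode pair, $U$ a smooth real radial function of compact support, and $H=\Delta_x+\Delta_y+V(x)+U(y+\varkappa x)$. The unitary operators
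\[
(M_t\Phi)(x,y)=t^{-3/2}e^{i|y|^2/4t}\Phi(x,y/t)
\]
transform the Schr\"odinger equation into
\begin{equation}\label{eq:lens}
i\partial_t\Phi=\big(\Delta_x+V(x)+U(t\xi+\varkappa x)+t^{-2}\Delta_\xi\big)\Phi,\qquad\xi=y/t .
\end{equation}
Let $g\in C_c^\infty(\{1<|\xi|<2\})$ with $\|g\|=1$. Since $\phi$ decays rapidly, Cook's argument shows that $\Omega=\lim e^{itH}M_t(\phi\otimes g)$ exists.

\begin{proposition}\label{pr:step}
Let $\eps>0$. For large $b$ there are a real radial $U_1\in C_c^\infty$ and a smooth $\tilde g$ with $|\tilde g|=|g|$ such that
\begin{equation}\label{eq:U1}
|\partial^\alpha U_1(z)|\le\eps C_\alpha\jap z^{-\nu-|\alpha|}\log^2(2+|z|)
\end{equation}
with absolute constants $C_\alpha$, and such that the objects $\tilde H,\tilde\Omega$ associated to $\tilde V,\psi_0,U+U_1,\tilde g$ satisfy $\|\tilde H-H\|\le\eps$ and $\|\tilde\Omega-\Omega\|\le\eps$.
\end{proposition}

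\pf Fix a smooth real $f$ with $f'=-1$ on $[0,1]$ and $f=0$ on $[2,\infty)$. Let $[z]$ be a smooth radial function, equal to $|z|$ for $|z|\ge1$ and with values in $[0,1]$ for $|z|\le1$. We shall choose large numbers $N,K,s,b$ in this order. Define $F>0$, $\tau$ and $U_1$ by
\[
\Lambda\varkappa^2F^2=N\lambda,\qquad\tau=K/\lambda,\qquad U_1(z)=F\tau f([z]/\tau).
\]
For fixed $N,K$ we have $F\asymp\gamma^{3/2}/(RT)$ and $\tau\asymp T/\gamma^2$. So by \eqref{eq:scales},
\[
F\tau\asymp\gamma^{-1/2}R^{-1}\asymp\gamma^{-1/2-2\nu}\tau^{-\nu}=o(\tau^{-\nu}\log^2\tau),
\]
because $1/2+2\nu<2$. Since $|\partial^\alpha U_1|\le C_\alpha F\tau\jap z^{-|\alpha|}$ and $U_1=0$ for $|z|\ge2\tau$, this gives \eqref{eq:U1}. Also $\|\tilde H-H\|\to0$ as $b\to\infty$.

We construct an approximate solution $e^{-i\Theta}\Xi$ of \eqref{eq:lens} for $\tilde H$ on $[s,\infty)$, where $\Theta(t,\xi)=\int_s^tU_1(t'\xi)\,dt'$. By Duhamel's formula the error is bounded by the jumps of $\Xi$ plus the time integral of the norm of the residual.

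The $\xi$-derivatives of $\Xi$ of order at most two will be bounded in norm by a constant $C_{N,K}$. Those of $\Theta$ of order one and two are $O(F\min(t,\tau)^2)$. So the term $t^{-2}\Delta_\xi$ contributes at most
\[
C_{N,K}\big(s^{-1}+F\tau+F^2\tau^3\big)=C_{N,K}/s+o(1).
\]
It remains to solve approximately
\begin{equation}\label{eq:Xi}
i\partial_t\Xi=\big(\tilde h+U(t\xi+\varkappa x)+U_1(t\xi+\varkappa x)-U_1(t\xi)\big)\Xi .
\end{equation}

(i) \emph{For $s\le t\le t_0:=(4\varkappa+1)R$ take $\Xi=\tilde\phi\otimes g$.} The terms $\tilde h$ and $U_1$ contribute $O(t_0(\sigma+FR))=o(1)$. As a function on $\R^3$, $\tilde\phi$ satisfies
\[
|\tilde\phi(x)|\le Ce^{-c|x|^{1-\nu/2}}+CA^{-1}|x|^{-1/2}\quad\text{for }|x|\ge a .
\]
For large $s$, the function $U(t\xi+\varkappa x)$ is supported in a ball of fixed radius in $x$ on which $|x|\ge ct$. Hence it contributes at most $C/s+CR^{1/2}/A=C/s+o(1)$.

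(ii) \emph{Let $t_0\le t\le3\tau$.} On the ball $|x|\le4R$ the term $U$ vanishes, and
\[
U_1(t\xi+\varkappa x)-U_1(t\xi)=\cv+O(FR^2/t),\qquad\cv=\varkappa Ff'(t|\xi|/\tau)\,x\cdot\xi/|\xi| .
\]
The remainder contributes $O(FR^2\log\tau)=o(1)$. Let $\varphi(t,\xi)\in\Ran\Pi$ solve
\begin{equation}\label{eq:two}
i\partial_t\varphi=(\hat h-\Pi\cv G\cv)\varphi,\qquad\varphi(t_0)=\Pi\phi,
\end{equation}
and take
\[
\Xi=\zeta(|x|/4R)\,(1-G\cv+G\cv G\cv)\varphi\;g(\xi).
\]
By the decay proved after \eqref{eq:stark}, the cutoff produces only errors $O(R^{-\infty})$. Since $\Pi\cv\Pi=0$ and $\hat hG=1-\Pi$,
\[
(\hat h+\cv)(1-G\cv+G\cv G\cv)\varphi=(\hat h-\Pi\cv G\cv)\varphi+\cv G\cv G\cv\varphi .
\]
We have $\|G\|\|\cv\|=O(\gamma^{1/2})$, $\|G\|\|\cv\|^2=O(\lambda)$, $\|G\|\|\partial_t\cv\|=O(\gamma^{1/2}\lambda)$ and $\|\partial_t\varphi\|=O(\lambda)$. So the residual of $i\partial_t-\hat h-\cv$ is $O(\gamma^{1/2}\lambda)$, and its integral is $o(1)$. Moreover $\Xi=\varphi g+o(1)$.

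Now identify $\Ran\Pi$ with $\C^2$ by means of an orthonormal basis $e_1=\phi+o(1)$, $e_2=\chi+o(1)$, and use the variable $z=t|\xi|/\tau$. By Proposition \ref{pr:spec} and \eqref{eq:stark}, equation \eqref{eq:two} becomes
\[
i\partial_z\varphi=\frac K{|\xi|}\big(\mathcal M(z)+o(1)\big)\varphi,\qquad
\mathcal M(z)=\begin{pmatrix}\theta^2-1&\theta\sqrt{1-\theta^2}\\ \theta\sqrt{1-\theta^2}&-\theta^2-Nf'(z)^2\end{pmatrix},
\]
on an interval from $z=o(1)$ to $z=3|\xi|$. Differentiating \eqref{eq:two} in $\xi$ gives the bounds on the $\xi$-derivatives of $\Xi$ used above.

The two eigenvalues of $\mathcal M$ are at distance at least $2\theta\sqrt{1-\theta^2}\ge c$. The eigenvector of the larger one is $e_1+O(1/N)$ at $z=0$. For $z\ge2$ it is $\theta e_1+\sqrt{1-\theta^2}e_2=\psi_0+o(1)$, with eigenvalue zero. The adiabatic theorem \cite{Ka} says that a solution starting in an eigenvector of a smooth family of Hermitian matrices with a uniform gap follows that eigenvector, up to a phase and an error $O(1/K)$. Therefore, uniformly in $1\le|\xi|\le2$,
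\[
\varphi(3\tau,\xi)=e^{i\alpha(\xi)}\psi_0+O(1/N)+O(C_N/K)+o(1).
\]
Here $\alpha(\xi)$ is $-K/|\xi|$ times the integral of the larger eigenvalue over $[0,2]$.

(iii) \emph{For $t\ge3\tau$ take $\Xi=\psi_0\otimes e^{i\alpha}g$.} Now $\Theta=\Theta(3\tau,\cdot)$ is constant in time. The potentials in \eqref{eq:Xi} vanish unless $|x|\ge ct$, where $|\psi_0|\le Ce^{-c|x|^{1-\nu/2}}$. So they contribute $o(1)$.

With $\tilde g=e^{i\alpha-i\Theta(3\tau,\cdot)}g$ we have proved
\[
\|e^{is\tilde H}M_s(\phi\otimes g)-\tilde\Omega\|\le C/N+C_N/K+C_{N,K}/s+o(1).
\]
As $b\to\infty$ the first vector tends to $e^{isH}M_s(\phi\otimes g)$, which is close to $\Omega$ for large $s$. \qed

\subsection{Proof of Theorem \ref{th:ce}}\label{ss:ind}
Start with a zero mode pair $(V_1,\phi_1)$, with $U=0$, and with some $g_1$ as above. Suppose that $H_n,\phi_n,g_n,\Omega_n$ have been constructed. Choose $t_n\ge t_{n-1}+1$ (with $t_0=0$) so large that
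\[
\|e^{-it_nH_n}\Omega_n-M_{t_n}(\phi_n\otimes g_n)\|+\|\one_{\{|x|\ge\sqrt{t_n}\}}\phi_n\|\le2^{-n}.
\]
Choose $a_n\ge a_{n-1}+2$ (with $a_0=0$) such that $V_n=r^{-\nu}$ for $r\ge a_n$. Apply Proposition \ref{pr:step} with $a=a_n$ and $\eps=2^{-n}/t_n$ to define step $n+1$. We take $b$ so large that the derivatives of $\tilde V-V_n$ of order at most $n$ are bounded by $a_n^{-\nu-n}$ on $[a_n,a_n+1]$.

The potentials converge to functions $V,U$ with the bounds stated in the theorem. This follows from \eqref{eq:U1} and from the fact that $q$ is a symbol of order $-\nu$ uniformly in $b$ and $R$. The vectors $\Omega_n$ converge to a unit vector $\Psi$. Since $t_n\|H-H_n\|\le2^{1-n}$, we get
\[
\|e^{-it_nH}\Psi-M_{t_n}(\phi_n\otimes g_n)\|\to0 .
\]
By \eqref{eq:psi0}, $\|\one_{\{|x|\le a_j\}}\phi_n\|\le\theta_1^{n-j}$ for $n\ge j$. Hence $\Psi$ is anomalous, with $d_n=a_{\lfloor n/2\rfloor}$. \qed

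\subsection{Proof of Theorem \ref{th:ce2}}
We return to arbitrary $\nu\in(0,2)$ and replace $\Delta+V$ by
\[
h=\begin{pmatrix}\Delta+V&-|\rho\rangle\\-\langle\rho|&e\end{pmatrix}\quad\text{on }L^2(\R^3)\oplus\C .
\]
For the first step take the positive function $\phi$ used above and a nonzero radial $\rho\ge0$ in $C_c^\infty$. Set $V=(\rho-\Delta\phi)/\phi$ and $e=\bk\rho\phi$. The quadratic form of $h$ at $(u,z)$ is
\[
\int\phi^2|\nabla(u/\phi)|^2+\int\rho\,\phi\,|u/\phi-z|^2 ,
\]
so the kernel of $h$ is spanned by $(\phi,1)$.

We take $a_1$ beyond the support of $\rho$. All modifications of $V$ then occur in $r\ge a_1$, and the radial kernel remains simple. Indeed, two independent zero modes would have a nonzero linear combination vanishing for large $r$, hence for $r\ge a_1$, and this would be a zero mode of the initial operator. Proposition \ref{pr:spec} used the region $r\le a$ only through local compactness and the description of the kernel, so it remains valid. The component $\phi_*$ of the normalized zero mode in $\C$ is multiplied by $\theta$ at each step, so it never vanishes and it tends to zero.

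Let $\Pi_*$ be the projection on $\C$. In Proposition \ref{pr:step} we now take $\tau=K/\lambda$ and
\[
U_1(y)=N\lambda\phi_*^{-2}f'(|y|/\tau)^2 .
\]
This is smooth, supported in $|y|\le2\tau$, and $|\partial^\alpha U_1|\le C_\alpha NK\phi_*^{-2}\tau^{-1-|\alpha|}$. Since $\inf_{|y|\le2\tau}\tau\varpi(|y|)/\jap y\to\infty$, for large $b$ we have $|\partial^\alpha U_1|\le\eps C_\alpha\jap y^{-1-|\alpha|}\varpi(|y|)$.

For large $s$ and $t\ge s$ the old potential $U(t\xi)$ vanishes, and the perturbation in \eqref{eq:lens} is exactly $\cv=U_1(t\xi)\Pi_*$. We take $\Theta=0$ and omit step (i). On $[s,3\tau]$ we use
\[
\Xi=\zeta(|x|/4R)(1-G\cv)\varphi\,g,\qquad i\partial_t\varphi=(\hat h+\Pi\cv)\varphi,\qquad\varphi(s)=\Pi\phi .
\]
Here $\|\cv\|=O(\lambda)$ and $\|G\|\|\cv\|=O(\gamma)$, and
\[
(\hat h+\cv)(1-G\cv)\varphi=(\hat h+\Pi\cv)\varphi-\cv G\cv\varphi .
\]
The functions $G\Pi_*\psi_j$ are $O(R^{-\infty})$ for $r>2R$, by the same argument as before. So the residual is $O(\gamma\lambda)$ and its integral is $o(1)$.

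Since $\Pi\Pi_*\Pi=\phi_*^2\proj\phi+o(1)$, the limiting matrix is $\mathcal M(z)+Nf'(z)^2$. It has the same eigenvectors and the same gap as $\mathcal M(z)$. The rest of \S\ref{ss:transfer} and the induction of \S\ref{ss:ind} apply without change. \qed

\section{Appendix: short range conditions}

Let $\xi^r$ be the smooth cutoff to $|x|\ge r$ used in \cite[Definition 2.30]{DaG}, and let $T:\ch^2\to\ch$ be compact. All norms below are those of operators $\ch^2\to\ch$. Condition (S) is the Enss condition $\int_1^\infty\|\xi^rT\|\,dr<\infty$. The definition in the arXiv version of \cite{DaG} has $[D,T]$ in place of $T$. This may be a misprint, but in any case that condition implies ours.

Indeed, let $W_\tau=e^{i\tau D}$. For $\tau\ge0$ the operator $W_\tau^*$ is a contraction in $\ch^2$, and $\xi^rW_\tau=W_\tau\xi^{re^{\tau/2}}$. By compactness, $\xi^rW_\tau TW_\tau^*\to0$ in norm as $\tau\to\infty$. Integrating the derivative with respect to $\tau$ we get
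\[
\|\xi^rT\|\le\int_0^\infty\|\xi^{re^{\tau/2}}[D,T]\|\,d\tau,\qquad\text{hence}\qquad
\int_1^\infty\|\xi^rT\|\,dr\le2\int_1^\infty\|\xi^r[D,T]\|\,dr .
\]
So Theorem \ref{th:ac} proves the conjecture of \cite{DaG} under either reading.

\end{document}
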